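\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{thm-restate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Mix}{\textsc{Mix}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator*{\avg}{avg}

\title{Multi-scale mixing and applications to\\ $1/5$-approximate Nash equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that finds a $1/5$-approximate Nash equilibrium of any two-player game with payoffs in $[0,1]$. More precisely, it achieves any constant larger than $(2-\sqrt2)/3\approx 0.1953$. The best published guarantee is $1/3+\delta$, and it took fifteen years to get there from $0.3393$. The algorithm solves a constant number of linear programs, and builds each one from dual solutions of earlier ones, mixed at many scales.

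Combined with nested multiplicative weights, as in the fast swap regret algorithms of \cite{PR24,DDFG24}, the method gives the same guarantee in two sublinear settings. For games with $n$ actions, it needs only $n\cdot\polylog(n)$ time and payoff queries, or $\polylog(n)$ bits of deterministic communication. In both models the best published guarantee is $0.382$.

The guarantee also holds, in polynomial time, for two-player Bayesian and extensive-form games.
\end{abstract}

\section{Introduction}
\label{sec:intro}

How close to a Nash equilibrium can an efficient algorithm get? A two-player game is given by payoff matrices $R,C\in[0,1]^{n\times n}$. For mixed strategies $x,y$, write $R(x,y)=x^\top Ry$ and $C(x,y)=x^\top Cy$. The regrets of the row and column players are
\[
\reg_R(x,y):=\max_{k\in[n]}R(k,y)-R(x,y),\qquad \reg_C(x,y):=\max_{j\in[n]}C(x,j)-C(x,y),
\]
and $(x,y)$ is an {\em $\eps$-approximate Nash equilibrium} ($\eps$-NE) if both are at most $\eps$.

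Exact equilibria are PPAD-hard to find \cite{DGP09,CDT09}. Under the exponential time hypothesis for PPAD, even some small constant $\eps$ requires quasi-polynomial time \cite{Rub16}. The central algorithmic question is therefore which constants can be reached in polynomial time. Early progress was quick: $3/4$ \cite{KPS09}, $1/2$ \cite{DMP09}, $0.382$ \cite{DMP07}, $0.364$ \cite{BBM10}, and, in 2007, $0.3393$ \cite{TS08}. The next improvement, to $1/3+\delta$, came in 2022 \cite{DFM23}. It is the best published bound we know of.\footnote{We recall an announcement of a constant near $0.31$ in a recent preprint, but have not confirmed the reference. Our survey of the most recent preprints on this problem is not complete.}

Our main result lowers the constant to below $1/5$. Throughout the paper,
\[
\eps^*:=\frac{2-\sqrt2}{3}=0.19526\ldots
\]

\begin{restatable}[Approximate Nash equilibrium]{theorem}{mainthm}
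\label{thm:main}
For every constant $\delta>0$, there is a deterministic polynomial-time algorithm that finds an $(\eps^*+\delta)$-NE of any two-player game.
\end{restatable}

The number of linear programs that the algorithm solves depends only on $\delta$. Our bound on this number is very large, so the result is not a practical method. We also do not claim that $\eps^*$ is optimal.

\subsection*{Queries, communication and large games}

Peng and Rubinstein \cite{PR24} showed that approximate {\em correlated} equilibria are extremely cheap. For any constant accuracy, their multi-scale swap regret algorithm finds one with $n\cdot\polylog(n)$ queries or $\polylog(n)$ bits of communication, and in polynomial time in extensive-form games. Nash equilibria of a sufficiently small constant accuracy cannot be found with these resources \cite{BR17,GR18,Rub15}. This leaves open how good a Nash equilibrium the same resources can buy. For queries and for communication, the best published answer is $(3-\sqrt5)/2+\delta\approx0.382$ \cite{FS16,CDF19}. We obtain $\eps^*+\delta$ in all three settings.

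\begin{restatable}[Query and computational complexity]{corollary}{querycor}
\label{cor:query}
For every constant $\delta>0$, there is a randomized algorithm that uses $n\cdot\polylog(n)$ payoff queries and arithmetic operations, and finds an $(\eps^*+\delta)$-NE with probability $1-n^{-\omega(1)}$.
\end{restatable}

This running time is about the square root of the size of the game.

\begin{restatable}[Communication complexity]{corollary}{commcor}
\label{cor:comm}
Suppose that each player knows only her own payoff matrix. For every constant $\delta>0$, there is a deterministic protocol with $\polylog(n)$ bits of communication after which both players know the same $(\eps^*+\delta)$-NE.
\end{restatable}

\begin{restatable}[Extensive-form games]{corollary}{efgcor}
\label{cor:efg}
For every constant $\delta>0$, an $(\eps^*+\delta)$-NE of a two-player extensive-form game with perfect recall, chance moves and payoffs in $[0,1]$ can be found in time polynomial in the size of the game tree.
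\end{restatable}

In the first two corollaries, the degree of the $\polylog$ depends on $\delta$.

\subsection*{Technique}

Fix a target accuracy $f$. Once $x$ is fixed, finding the best partner $y$ is a linear program. If no $y$ makes $(x,y)$ an $f$-NE, the dual solution is a weight $\rho\in[0,1]$ and strategies $u,v$ such that, for {\em every} $y$,
\[
\rho\,\big(R(u,y)-R(x,y)\big)+(1-\rho)\,\big(C(x,v)-C(x,y)\big)\ge f .
\]
We choose a sequence of strategies $x$ for which these inequalities cannot all hold.

To see the idea, suppose that $\rho$ is always $1/2$. We let each $x$ be a uniform mixture of {\em earlier} $u$'s, taken from many widely separated time scales $s\in[0,1]$. We test its inequality on a uniform mixture $y$ of {\em later} $v$'s from the same scales. Let $r(s)$ be the average row payoff of a $u$ against a $v$ that comes one scale-$s$ step later. On average, $R(u,y)=\int_0^1 r(s)\,ds$. A component of $x$ and a component of $y$ are separated by the {\em larger} of their two scales, so on average $R(x,y)=\int_0^1 2s\,r(s)\,ds$. The difference is at most $\int_0^{1/2}(1-2s)\,ds=1/4$. The same holds for the column player, so $f\le 1/4$.

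Two savings lead from $1/4$ to $\eps^*$. First, a pair with two very high payoffs already gives an $f$-NE, so we may assume that no such pair appears. Second, the cancellation needs only three quarters of the mass of $x$, and we spend the rest on a maximin strategy.

The remaining obstacle is that $\rho$ varies, and the terms cancel only between inequalities with nearly equal weights. We would like to build $x$ from earlier answers that had the same $\rho$, but $\rho$ is revealed only after $x$ is chosen. We resolve this circularity as one does in calibrated forecasting: $x$ is made to depend continuously on a forecast of $\rho$, and we locate a forecast that comes true.

\subsection{Related work}

\paragraph{Approximation algorithms}
The algorithms of \cite{TS08,DFM23} descend to a stationary point of the maximum regret, and then combine it with a few strategies derived from its dual solution. Our algorithm performs no descent. It borrows three elementary ingredients from this literature. The linear program for a fixed $x$ is used in \cite{TS08}. Trading one player's regret for the other's by mixing in a best response is used in \cite{DMP07,BBM10}. The case analysis on the players' maximin values is from \cite{CDF19}. Arbitrary constant accuracy is possible in quasi-polynomial time \cite{LMM03}; see \cite{Gol26} for lower bounds on the dependence on $\eps$.

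\paragraph{Query and communication complexity}
Goldberg and Pastink \cite{GP14} obtained $0.438$ with polylogarithmic communication, and Czumaj et al.~\cite{CDF19} improved this to $0.382$. Fearnley and Savani \cite{FS16} obtained $0.382$ with a nearly linear number of queries. For a small constant accuracy, $n^{2-o(1)}$ bits are necessary \cite{GR18}, following the polynomial lower bound of \cite{BR17}. By our results, such lower bounds, as well as the hardness result of \cite{Rub16}, cannot extend to any constant above $\eps^*$.

\paragraph{Swap regret and calibration}
Our sublinear algorithms nest a constant number of multiplicative weights threads, where each thread restarts whenever a slower one moves. This structure is taken from the swap regret algorithms of Peng and Rubinstein \cite{PR24} and of Dagan, Daskalakis, Fishelson and Golowich \cite{DDFG24}. Interpolating between two adjacent forecasts whose errors have opposite signs is a classical step in calibration \cite{FV98,Fos99}.

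\paragraph{Extensive-form games}
The sequence form \cite{KMS96,vS96} makes two-player extensive-form games bilinear. Constant-accuracy Nash equilibria are PPAD-hard already in two-player Bayesian games \cite{Rub15}. Correlated equilibria admit a PTAS \cite{PR24,DDFG24}, while high-accuracy correlated equilibria of general polytope games were recently shown to be PPAD-complete \cite{ADF26}.

\section{Preliminary}
\label{sec:pre}

\paragraph{Notation}
Let $[n]=\{1,\ldots,n\}$ and $[0:n]=\{0,\ldots,n\}$, and let $\Delta_n$ be the set of distributions over $[n]$. We identify an action with its point mass. The expressions $R(x,y)$ and $C(x,y)$ are extended bilinearly to all nonnegative vectors. Distances between strategies, and Lipschitz constants, refer to the $\ell_1$ norm. We assume that $n\ge3$.

\subsection{Certificates}

\begin{definition}[Certificate]
A {\em certificate} is a triple $\gamma=(\rho,u,v)\in[0,1]\times\Delta_n\times\Delta_n$. Its value at $(x,y)$ is
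\[
\Gamma(x,\gamma,y):=\rho\,\big(R(u,y)-R(x,y)\big)+(1-\rho)\,\big(C(x,v)-C(x,y)\big).
\]
\end{definition}

The value is linear in $y$ and $1$-Lipschitz in $x$. It is $2$-Lipschitz in $\rho$.

\begin{lemma}
\label{lem:lp}
Given $x\in\Delta_n$ and $f>0$, one can find in polynomial time either a $y$ such that $(x,y)$ is an $f$-NE, or a certificate $\gamma$ with $\Gamma(x,\gamma,y)\ge f$ for all $y\in\Delta_n$.
\end{lemma}
\begin{proof}
Let $v$ be a best response of the column player to $x$. Consider the zero-sum game in which the minimizer picks $y$ and the maximizer picks $k\in[0:n]$, with payoff
\begin{equation}
\label{eq:aux}
g_y(0)=C(x,v)-C(x,y),\qquad g_y(k)=R(k,y)-R(x,y)\quad(k\in[n]).
\end{equation}
We have $\max_k g_y(k)=\max\{\reg_R(x,y),\reg_C(x,y)\}$. If the value of this game is at most $f$, return an optimal $y$. Otherwise, write an optimal strategy of the maximizer as $(1-\rho,\rho u)$ and return $(\rho,u,v)$.
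\end{proof}

\subsection{Useful tools}

A pair with a large sum of payoffs can be turned into an approximate equilibrium.

\begin{lemma}
\label{lem:pair}
Let $f\le1/2$, and suppose that $R(u,v)+C(u,v)>2-\frac{f}{1-f}$. Then an $f$-NE is obtained from $(u,v)$ by mixing one of the two strategies with a best response to the other.
\end{lemma}
\begin{proof}
Let $d_R=1-R(u,v)$ and $d_C=1-C(u,v)$, and assume by symmetry that $d_C\ge d_R$. Let $v^+$ be a best response to $u$. Put $\tau=1/(1+d_C-d_R)$ and $y=\tau v+(1-\tau)v^+$. Then
\[
\reg_C(u,y)\le\tau d_C,\qquad \reg_R(u,y)\le1-\tau(1-d_R)=\tau d_C .
\]
The inequality $\tau d_C\le f$ is equivalent to $(1-f)d_C+fd_R\le f$. This holds because $f\le 1-f$ and $d_C+d_R<f/(1-f)$.
\end{proof}

The last two tools are needed only for the sublinear algorithms. The first is the standard guarantee of Multiplicative Weights Update (MWU).

\begin{lemma}[\cite{AHK12}]
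\label{lem:mwu}
Let $H\ge16\ln(n+1)/\delta^2$. Run MWU for $H$ rounds on at most $n+1$ experts with rewards in $[-1,1]$, where each reward vector may depend on the current distribution. Then the average reward of every expert exceeds the average expected reward of MWU by at most $\delta$.
\end{lemma}

The second is the sampling argument of \cite{Alt94,LMM03}, which follows from Hoeffding's inequality and a union bound.

\begin{lemma}
\label{lem:sample}
Let $u^\circ\in\Delta_n$, and let $u$ be the empirical distribution of $s=\lceil\ln^2(n)/\delta^2\rceil$ independent samples from $u^\circ$. With probability at least $1-2n^{1-2\ln n}>0$, we have $|R(u,j)-R(u^\circ,j)|\le\delta$ for all $j\in[n]$.
\end{lemma}

We call such a $u$ a {\em sparsification} of $u^\circ$.

\section{Multi-scale mixing}
\label{sec:mix}

This section proves our main result.

\mainthm*

We may assume that $\delta\le1/20$ is rational. Set
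\[
f:=\eps^*+\delta<\frac14,\qquad \sigma:=2-\frac{f}{1-f}.
\]
(To keep all numbers rational, one can perturb $\delta$ slightly so that $f$ is rational.) The constant $\eps^*$ solves $9\eps=2-\frac{\eps}{1-\eps}$. Since $\sigma-f$ decreases in $f$, we get
\begin{equation}
\label{eq:const}
\frac{\sigma-f}{8}\le\eps^*.
\end{equation}

We consider procedures that make adaptive {\em queries} $x_1,\ldots,x_K\in\Delta_n$. The {\em answer} to $x_i$ is an arbitrary certificate $\gamma_i=(\rho_i,u_i,v_i)$.

\begin{definition}[Consistent run]
\label{def:consistent}
A run is {\em consistent} if, for all $i,j\in[K]$,
\[
\Gamma(x_i,\gamma_i,v_j)\ge f\qquad\text{and}\qquad R(u_i,v_j)+C(u_i,v_j)\le\sigma .
\]
\end{definition}

\begin{lemma}[Main lemma]
\label{lem:main}
There are a number $K$, depending only on $\delta$, and a deterministic procedure $\Mix(x^*)$ that makes $K$ queries and has the following properties.
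\begin{enumerate}
\item Each $x_i$ is a convex combination of $x^*,u_1,\ldots,u_{i-1}$. Its coefficients are computed from $\rho_1,\ldots,\rho_{i-1}$ alone, with a number of arithmetic operations and comparisons that depends only on $\delta$.
\item If $R(x^*,y)\ge f$ for all $y\in\Delta_n$, then no run is consistent.
\end{enumerate}
\end{lemma}

The procedure never looks at the game. We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Compute $y_0$ minimizing $\max_kR(k,y_0)$, and $x_0$ minimizing $\max_jC(x_0,j)$. If both minima are at most $f$, then $(x_0,y_0)$ is an $f$-NE, because payoffs are nonnegative. Otherwise, after possibly exchanging the players, the minimax theorem gives an $x^*$ with $R(x^*,y)\ge f$ for all $y$.

Run $\Mix(x^*)$ and answer each query with Lemma \ref{lem:lp}, stopping if that lemma returns an $f$-NE. If it never does, the first condition of Definition \ref{def:consistent} holds for all $i,j$. By Lemma \ref{lem:main}, the second condition fails for some $i,j$, and Lemma \ref{lem:pair} turns $(u_i,v_j)$ into an $f$-NE. We solve only a constant number of linear programs, so the bit lengths and the running time are polynomial.
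\end{proof}

It remains to prove Lemma \ref{lem:main}. Section \ref{sec:schedule} fixes the mass placed on each scale, and Section \ref{sec:induction} adds the scales one at a time.

\subsection{The schedule}
\label{sec:schedule}

A {\em label} is a number $t\in[0,1]$. It stands for the forecast that the weight $\rho$ will be
\[
\theta(t):=\frac{t^2}{t^2+(1-t)^2}.
\]
The function $\theta$ is increasing and $2$-Lipschitz, with $\theta(0)=0$ and $\theta(1)=1$. Let $p=p(t)$ be the point of $[1/4,3/4]$ nearest to $t$, and let $q=1-p$.

There are $2J$ scales, where $J:=\lceil12/\delta\rceil$. The numbers $A_\ell(t)$ and $B_\ell(t)$ are the masses that the two players place on the first $\ell$ scales. With $z=\ell/J$, they are
\begin{align*}
A_\ell&=\frac{zp}{q+zp}, & B_\ell&=\frac{zq}{p+zq} &&\text{for }0\le\ell\le J,\\
A_\ell&=1-\frac{q^2}{B_\ell}, & B_\ell&=q+(z-1)p &&\text{for }J\le\ell\le2J.
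\end{align*}
Both lines give $(A_J,B_J)=(p,q)$. The two sequences are increasing. They start from $A_0=B_0=0$ and end at $A_{2J}=1-q^2$ and $B_{2J}=1$. For $\ell<2J$, define
\[
a_\ell=A_{\ell+1}-A_\ell,\qquad b_\ell=B_{\ell+1}-B_\ell,\qquad
\lambda_\ell=\frac{a_\ell}{1-A_\ell},\qquad \mu_\ell=\frac{b_\ell}{1-B_\ell}.
\]
Note that $\lambda_\ell,\mu_\ell\in[0,1]$. Let $P=\{(r,c)\in[0,1]^2:r+c\le\sigma\}$. The {\em cost} of the first $\ell$ scales is defined by $h_0=0$ and
\begin{equation}
\label{eq:cost}
h_{\ell+1}=h_\ell+\max_{(r,c)\in P}\Big\{\theta\big((1-A_\ell)b_\ell-a_\ell B_\ell\big)\,r+(1-\theta)\big((1-B_\ell)a_\ell-A_\ell b_\ell\big)\,c\Big\}.
\end{equation}
All of these quantities are functions of $t$. Since $p,q\ge1/4$, every denominator is bounded below in terms of $J$. Hence all of them are Lipschitz in $t$, with constants that depend only on $J$.

\begin{lemma}[Total cost]
\label{lem:cost}
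For every label $t$, we have $h_{2J}-\theta q^2f\le\eps^*+\delta/4$.
\end{lemma}
\begin{proof}
The two coefficients in Eq.~\eqref{eq:cost} can be written as
\begin{align*}
(1-A_\ell)b_\ell-a_\ell B_\ell&=B_{\ell+1}(1-A_{\ell+1})-B_\ell(1-A_\ell)+a_\ell b_\ell,\\
(1-B_\ell)a_\ell-A_\ell b_\ell&=A_{\ell+1}(1-B_{\ell+1})-A_\ell(1-B_\ell)+a_\ell b_\ell .
\end{align*}
In the first phase, $dA/dz\le p/q\le3$. In the second phase, $dA/dz=pq^2/B^2\le1$. Therefore $a_\ell\le3/J$, and the terms $a_\ell b_\ell$ contribute at most $3/J\le\delta/4$ to $h_{2J}$ in total.

For $\ell\le J$, we have $B_\ell(1-A_\ell)=q^2w(z)$ and $A_\ell(1-B_\ell)=p^2w(z)$, where
\[
w(z)=\frac{z}{(p+zq)(q+zp)} .
\]
Since $1/w(z)=pq(z+1/z)+p^2+q^2$, the function $w$ increases from $w(0)=0$ to $w(1)=1$.

For $\ell\ge J$, the product $B_\ell(1-A_\ell)=q^2$ is constant. The product $A_\ell(1-B_\ell)=1+q^2-B_\ell-q^2/B_\ell$ is nonincreasing, because $B_\ell\ge q$. So the second phase adds nothing beyond the terms $a_\ell b_\ell$, and
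\[
h_{2J}\le\frac\delta4+\max_{(r,c)\in P}\big\{\theta q^2r+(1-\theta)p^2c\big\}.
\]

If $t\in[1/4,3/4]$, then $p=t$ and
\[
\theta q^2=(1-\theta)p^2=\frac{t^2(1-t)^2}{t^2+(1-t)^2}\le\frac18 .
\]
Thus $h_{2J}-\theta q^2f\le\delta/4+(\sigma-f)/8$, and Eq.~\eqref{eq:const} applies.

If $t<1/4$, then $\theta<1/10$ and $p=1/4$, so $\theta q^2+(1-\theta)p^2=1/16+\theta/2<1/8<\eps^*$. The case $t>3/4$ is symmetric.
\end{proof}

\subsection{Adding one scale at a time}
\label{sec:induction}

Fix a scale $\ell$, a label $t$ and strategies $X,Y,U,V\in\Delta_n$. Write $\theta=\theta(t)$, $A=A_\ell(t)$ and $B=B_\ell(t)$, and let $\wt X=(1-A)X$ and $\wt Y=(1-B)Y$. Define
\begin{align}
\Psi_\ell(t,X,Y,U,V):={}&\ \theta\,\Big[(1-A)R(U,\wt Y)-R(\wt X,\wt Y)-B\cdot R(\wt X,V)\Big]\notag\\
&+(1-\theta)\Big[(1-B)C(\wt X,V)-C(\wt X,\wt Y)-A\cdot C(U,\wt Y)\Big].\label{eq:psi}
\end{align}
This is the value of the certificate $(\theta,U,V)$ at the pair $(\wt X+AU,\ \wt Y+BV)$, with the terms $R(U,V)$ and $C(U,V)$ deleted. One should think of $X,Y$ as the contribution of the larger scales and of $U,V$ as a summary of the first $\ell$ scales. The cost $h_\ell$ replaces the deleted terms.

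Let $\mU$ and $\mV$ be the convex hulls of all the $u_i$ and of all the $v_i$ in the {\em entire} run of $\Mix$, including answers given after the subroutine under discussion has returned. By linearity, a consistent run satisfies
\begin{equation}
\label{eq:hull}
\Gamma(x_i,\gamma_i,Y)\ge f\quad\text{and}\quad R(U,Y)+C(U,Y)\le\sigma\qquad\text{for all } i\in[K],\ U\in\mU,\ Y\in\mV .
\end{equation}

\begin{lemma}
\label{lem:induction}
For every $\ell\in[0:2J]$, $L\ge0$ and $\eta>0$, there is a subroutine $\Mix_\ell$ with the following behavior. Its input is an $L$-Lipschitz curve $X:[0,1]\to\Delta_n$. The number of its queries depends only on $J,\ell,L,\eta$. It returns a label $t$ and strategies $U\in\mU$ and $V\in\mV$. If the entire run is consistent, then
\begin{equation}
\label{eq:invariant}
\Psi_\ell(t,X(t),Y,U,V)\ge f-h_\ell(t)-\eta\qquad\text{for all }Y\in\mV .
\end{equation}
\end{lemma}

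\begin{proof}
We use induction on $\ell$.

\paragraph{Base case}
Let $M=\lceil(L+4)/\eta\rceil$. Query $X(m/M)$ for every $m\in[0:M]$, and denote the answers by $(\rho_m,u_m,v_m)$. The forecast errors $d_m=\rho_m-\theta(m/M)$ satisfy $d_0\ge0\ge d_M$. Hence there are $m<M$ and $\tau\in[0,1]$ with $\tau d_m+(1-\tau)d_{m+1}=0$.

Let $t=m/M$ and $\rho=\tau\rho_m+(1-\tau)\rho_{m+1}$, so that $|\rho-\theta(t)|\le2/M$. Define $U\in\mU$ and $V\in\mV$ by
\[
\rho U=\tau\rho_mu_m+(1-\tau)\rho_{m+1}u_{m+1},\qquad
(1-\rho)V=\tau(1-\rho_m)v_m+(1-\tau)(1-\rho_{m+1})v_{m+1},
\]
taking $U=u_m$ if $\rho=0$, and $V=v_m$ if $\rho=1$. Return $(t,U,V)$.

For $Y\in\mV$, the value of $(\rho,U,V)$ at $(X(t),Y)$ is a convex combination of the values of the two answers at $(X(t),Y)$. Both were given at queries within distance $L/M$ of $X(t)$. By Eq.~\eqref{eq:hull}, this value is at least $f-L/M$. Replacing $\rho$ by $\theta(t)$ loses at most $4/M$ and yields $\Psi_0(t,X(t),Y,U,V)$. This proves Eq.~\eqref{eq:invariant} for $\ell=0$.

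\paragraph{The inductive step}
Let $\omega\in(0,1)$ be a small number, to be chosen in terms of $J,L,\eta$. Set
\[
M=\lceil4/\omega^2\rceil,\qquad N=\lceil2(M+1)/\omega\rceil .
\]
For $m\in[0:M]$, let $\varphi_m(t)=\max\{0,1-|Mt-m|\}$. These hat functions sum to $1$ on $[0,1]$. Algorithm \ref{algo:mix} keeps $M+1$ {\em buckets}, where bucket $m$ remembers the outputs whose labels were close to $m/M$.

\begin{algorithm}[!htbp]
\caption{$\Mix_{\ell+1}$ on the input curve $X$}
\label{algo:mix}
\begin{algorithmic}[1]
\State $Z_m\leftarrow X(0)$ for all $m\in[0:M]$
\For{$i=1,2,\ldots,N$}
\State Define the curve $X_i(t)=(1-\lambda_\ell(t))\,X(t)+\lambda_\ell(t)\sum_m\varphi_m(t)Z_m$
\State $(t_i,U_i,V_i)\leftarrow\Mix_\ell(X_i)$ \Comment{with accuracy $\eta/2$}
\State $U_i'\leftarrow\sum_m\varphi_m(t_i)Z_m$ \Comment{read the buckets}
\State $Z_m\leftarrow(1-\varphi_m(t_i))Z_m+\varphi_m(t_i)U_i$ for all $m$ \Comment{write to the buckets}
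\EndFor
\State Choose a nonempty $I\subseteq[N]$ that satisfies Eq.~\eqref{eq:window} \label{line:window}
\State \Return $t=t_{\min I}$, $\ U=\avg_{i\in I}U_i$, $\ V=\avg_{i\in I}V_i$
\end{algorithmic}
\end{algorithm}

The Lipschitz constant of $X_i$ is at most $L+2M+2\,\mathrm{Lip}(\lambda_\ell)$. So the inductive hypothesis applies to all $N$ calls with the same parameters.

\paragraph{Links between calls}
Put $U_0=X(0)$, and view each bucket as a formal mixture of the indices $0,1,\ldots,N$. Call $i$ removes a fraction $\varphi_m(t_i)$ of bucket $m$, and replaces it with mass of index $i$. Let $\pi(k,i)$ be the total mass of index $k$ that call $i$ removes. These numbers depend only on the labels, and
\[
U_i'=\sum_{k<i}\pi(k,i)U_k,\qquad \sum_{k\ge0}\pi(k,i)=1,\qquad \sum_i\pi(k,i)\le1\ \ (k\ge1),\qquad \sum_i\pi(0,i)\le M+1 .
\]
If $k\ge1$ and $\pi(k,i)>0$, then calls $k$ and $i$ use a common bucket, so $|t_k-t_i|\le2/M$.

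We claim that there is a nonempty $I\subseteq[N]$ with
\begin{equation}
\label{eq:window}
\max_{k,i\in I}|t_k-t_i|\le\omega\qquad\text{and}\qquad\sum_{k,i\in I}\pi(k,i)\ge(1-\omega)|I| .
\end{equation}
The total link mass inside $[N]$ is at least $N-(M+1)\ge(1-\omega/2)N$. Cut $[0,1]$ with a uniformly shifted grid of mesh $\omega$. A link is cut with probability at most $2/(M\omega)\le\omega/2$. So for some shift, the uncut links have mass at least $(1-\omega)N$. For that shift, the calls whose labels lie in one of the cells form the required set. Line \ref{line:window} can find $I$ by exhaustive search.

\paragraph{Averaging the inequalities}
Assume that the run is consistent, and fix $Y\in\mV$. Below, $O(\omega)$ hides constants that depend only on $J$ and $L$, and not on $M$ or $N$. Write $\theta,A,B,a,b,\mu$ for the values of $\theta,A_\ell,B_\ell,a_\ell,b_\ell,\mu_\ell$ at the returned label $t$. Put
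\[
\wt X=(1-A-a)X(t),\qquad \wt Y=(1-B-b)Y .
\]
For $i\in I$, let
\[
V_i'=\sum_{k\in I}\pi(i,k)V_k+\Big(1-\sum_{k\in I}\pi(i,k)\Big)V_i\ \in\ \mV .
\]
Thus $U_i'$ mixes the predecessors of call $i$, and $V_i'$ mixes its successors. Define the average payoffs of a link by
\[
r=\frac1{|I|}\sum_{k,i\in I}\pi(k,i)R(U_k,V_i),\qquad c=\frac1{|I|}\sum_{k,i\in I}\pi(k,i)C(U_k,V_i).
\]
The weights in these sums add up to at most $1$, so Eq.~\eqref{eq:hull} gives $(r,c)\in P$.

By Eq.~\eqref{eq:window}, the matrix $(\pi(k,i))_{k,i\in I}$ has row and column sums at most $1$, and it misses at most $\omega|I|$ of the mass of a doubly stochastic matrix. Hence, with all averages taken over $i\in I$,
\begin{equation}
\label{eq:shift}
\begin{gathered}
\|\avg U_i'-U\|_1\le2\omega,\qquad \|\avg V_i'-V\|_1\le2\omega,\\
\avg R(U_i,V_i')\ \text{ and }\ \avg R(U_i',V_i)\ \text{ lie in }[r,r+\omega],\\
\avg C(U_i,V_i')\ \text{ and }\ \avg C(U_i',V_i)\ \text{ lie in }[c,c+\omega].
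\end{gathered}
\end{equation}

Apply the inductive hypothesis to call $i\in I$, with the test strategy $(1-\mu)Y+\mu V_i'\in\mV$. The row strategy in that inequality is $X_i(t_i)=(1-\lambda_\ell(t_i))X(t_i)+\lambda_\ell(t_i)U_i'$. Now replace $t_i$ by $t$ in the curve $X$ and in all functions of the schedule, while keeping $U_i'$ as it is. Since $|t_i-t|\le\omega$, both sides change by $O(\omega)$. The two scaled strategies in Eq.~\eqref{eq:psi} become $\wt X+aU_i'$ and $\wt Y+bV_i'$, and we get
\begin{equation}
\label{eq:call}
\theta F_i+(1-\theta)G_i\ge f-h_\ell(t)-\eta/2-O(\omega),
\end{equation}
where
\begin{align*}
F_i&=(1-A)\,R(U_i,\wt Y+bV_i')-R(\wt X+aU_i',\wt Y+bV_i')-B\cdot R(\wt X+aU_i',V_i),\\
G_i&=(1-B)\,C(\wt X+aU_i',V_i)-C(\wt X+aU_i',\wt Y+bV_i')-A\cdot C(U_i,\wt Y+bV_i').
\end{align*}
Expand these expressions, drop the nonpositive terms $-ab\,R(U_i',V_i')$ and $-ab\,C(U_i',V_i')$, and average with Eq.~\eqref{eq:shift}. This gives
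\begin{align*}
\avg F_i&\le(1-A-a)R(U,\wt Y)-R(\wt X,\wt Y)-(B+b)R(\wt X,V)+\big((1-A)b-aB\big)r+O(\omega),\\
\avg G_i&\le(1-B-b)C(\wt X,V)-C(\wt X,\wt Y)-(A+a)C(U,\wt Y)+\big((1-B)a-Ab\big)c+O(\omega).
\end{align*}
The first three terms of the two lines are the two brackets of $\Psi_{\ell+1}(t,X(t),Y,U,V)$. The terms with $r$ and $c$, weighted by $\theta$ and $1-\theta$, add up to at most $h_{\ell+1}(t)-h_\ell(t)$ by Eq.~\eqref{eq:cost}. Together with Eq.~\eqref{eq:call}, we obtain
\[
\Psi_{\ell+1}(t,X(t),Y,U,V)\ge f-h_{\ell+1}(t)-\eta/2-O(\omega).
\]
Choose $\omega$ so that the last term is at most $\eta/2$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Let $\Mix(x^*)$ run $\Mix_{2J}$ on the constant curve $X\equiv x^*$, with accuracy $\eta=\delta/4$. The number of queries depends only on $\delta$. The first property follows from the construction: every curve and every bucket is a mixture of $x^*$ and earlier $u_i$'s, and every decision depends only on the earlier $\rho_i$'s.

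For the second property, suppose that some run is consistent, and let $(t,U,V)$ be its output. At scale $2J$ we have $B=1$, $\wt Y=0$ and $\wt X=q^2x^*$. So for any $Y\in\mV$,
\[
\Psi_{2J}(t,x^*,Y,U,V)=-\theta q^2R(x^*,V)\le-\theta q^2f .
\]
By Lemma \ref{lem:induction} and Lemma \ref{lem:cost},
\[
f\le h_{2J}(t)-\theta q^2f+\delta/4\le\eps^*+\delta/2 .
\]
This contradicts $f=\eps^*+\delta$.
\end{proof}

\section{Applications}
\label{sec:app}

Lemma \ref{lem:main} allows arbitrary answers, and it tests them only on the $K$ strategies $v_j$. We can therefore replace each linear program by a learner that guesses a certificate and improves it after every failure. Algorithm \ref{algo:nested} does this, with one MWU thread for each of the $K$ queries.

Keep $f$, $\sigma$ and $K$ as in Section \ref{sec:mix}. Let $H=\lceil16\ln(n+1)/\delta^2\rceil$, and let $s$ be as in Lemma \ref{lem:sample}.

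\paragraph{Preprocessing}
Run MWU over the rows for $H$ rounds. In each round, sparsify the current distribution to $u$, choose a column $j$ that minimizes $R(u,j)$, and give MWU the rewards $R(\cdot,j)$. Let $x^*$ be the average of the $u$'s, and let $y_0$ be the average of the $j$'s. Lemmas \ref{lem:mwu} and \ref{lem:sample} give
\[
\min_jR(x^*,j)\ge\max_kR(k,y_0)-2\delta .
\]
Do the same for the column player, and call the analogue of $y_0$ by the name $x_0$. If $\max_kR(k,y_0)$ and $\max_jC(x_0,j)$ are both at most $f+2\delta$, output $(x_0,y_0)$. Otherwise, after possibly exchanging the players, $R(x^*,y)\ge f$ for all $y$, and we run Algorithm \ref{algo:nested}.

\paragraph{Threads}
Thread $i$ is an instance of MWU over the experts $[0:n]$. Write its current distribution as $(1-\rho^\circ,\rho^\circ u^\circ)$. It answers the query $x_i$ with $(\rho_i,u_i,v_i)$, where $\rho_i$ is $\rho^\circ$ rounded down to a multiple of $\delta$, $u_i$ is a sparsification of $u^\circ$, and $v_i$ is a pure best response to $x_i$. This answer is stored until the thread is updated or restarted.

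\begin{algorithm}[!htbp]
\caption{Nested MWU}
\label{algo:nested}
\begin{algorithmic}[1]
\State Start threads $1,\ldots,K$
\Loop
\State Run $\Mix(x^*)$, with thread $i$ answering the $i$-th query
\If{$R(u_i,v_j)+C(u_i,v_j)>\sigma$ for some $i,j$}
\State \Return the $f$-NE of Lemma \ref{lem:pair}
\EndIf
\State Find $i,j$ with $\Gamma(x_i,\gamma_i,v_j)<f$ \Comment{they exist by Lemma \ref{lem:main}}
\State Update thread $i$ with the rewards $g_{v_j}$ of Eq.~\eqref{eq:aux}, for $x=x_i$ and $v=v_i$
\State Restart threads $i+1,\ldots,K$
\If{thread $i$ has been updated $H$ times since it was last started}
\State \Return $(x_i,\bar y)$, where $\bar y$ is the average of the $v_j$'s used in these updates \label{line:return}
\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:nested}
Suppose that all sparsifications succeed. Then Algorithm \ref{algo:nested} stops within $H^K$ iterations and returns an $(f+4\delta)$-NE. Every strategy that it queries or returns has support size $O((H+K)s)$.
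\end{lemma}
\begin{proof}
Consider the vector of update counts of the $K$ threads. It increases lexicographically in each iteration, and it lies in $[0:H-1]^K$ until the algorithm stops. This bounds the number of iterations.

Suppose that the algorithm returns on Line \ref{line:return}. Since thread $i$ was last started, the answers of threads $1,\ldots,i-1$ have not changed. So $x_i$ has not changed either. In each of the $H$ updates, the expected reward of the thread is
\[
\Gamma\big(x_i,(\rho^\circ,u^\circ,v_i),v_j\big)\le\Gamma(x_i,\gamma_i,v_j)+3\delta<f+3\delta .
\]
Here sparsifying $u^\circ$ costs $\delta$, and rounding $\rho^\circ$ costs $2\delta$. The rewards $g_y$ are linear in $y$, so Lemma \ref{lem:mwu} gives
\[
\max\{\reg_R(x_i,\bar y),\reg_C(x_i,\bar y)\}=\max_{k\in[0:n]}g_{\bar y}(k)\le f+4\delta .
\]
Finally, $x^*$ has support size at most $Hs$, each $u_i$ has support size at most $s$, and each $v_j$ is pure. The bound on the supports follows from the first part of Lemma \ref{lem:main}.
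\end{proof}

The accuracy is $f+4\delta=\eps^*+5\delta$. In the next two proofs we rescale $\delta$ accordingly.

\subsection{Query and computational complexity}

\querycor*
\begin{proof}
For constant $\delta$, the number $K$ is a constant, and $H$, $s$ and $H^K$ are $\polylog(n)$. Every best response and every reward vector is computed against a strategy of support size $\polylog(n)$. So each iteration, and also the preprocessing, reads $\polylog(n)$ rows and columns and takes $n\cdot\polylog(n)$ operations. There are $\polylog(n)$ sparsifications in total. By Lemma \ref{lem:sample}, all of them succeed with probability $1-n^{-\omega(1)}$.
\end{proof}

\subsection{Communication complexity}

\commcor*
\begin{proof}
Each player first rounds her payoffs down to multiples of $\delta$. This changes every regret by at most $\delta$.

A player who knows her own matrix can find a sparsification deterministically, since one exists by Lemma \ref{lem:sample}. So each player performs her half of the preprocessing alone. The players announce the resulting strategies, and whether their values are at most $f+2\delta$. Suppose that the row player, Alice, is the one who holds $x^*$.

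Alice maintains all the threads. For each query she sends $\rho_i$ and $u_i$. Both players can compute $x_i$ from $x^*$ and the earlier messages, and Bob replies with $v_i$. After each run of $\Mix$, Bob sends the entries $C(k,v_j)$ for all $j\in[K]$ and all rows $k$ in the supports of $x^*,u_1,\ldots,u_K$. With these entries, Alice can evaluate every test of Algorithm \ref{algo:nested} and every reward vector. She announces the violated pair $(i,j)$. If the algorithm ends through Lemma \ref{lem:pair}, the players also exchange the two payoffs of that pair and one best response.

Each of the $\polylog(n)$ iterations uses $\polylog(n)$ bits, and the transcript determines the output.
\end{proof}

\subsection{Extensive-form games}

\efgcor*
\begin{proof}
Apply the proof of Theorem \ref{thm:main} to the normal form of the game. The number $K$ does not depend on the number of pure strategies, so we only need to implement each step efficiently.

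We represent mixed strategies in sequence form \cite{KMS96,vS96}. The strategy sets become polytopes $\mathcal X$ and $\mathcal Y$ with polynomially many variables and constraints. The payoffs $R$ and $C$ are bilinear, and mixing strategies corresponds to taking convex combinations. So $\Mix$, best responses and Lemma \ref{lem:pair} can all be carried out in this representation.

The maximin strategies are solutions of bilinear zero-sum games over $\mathcal X\times\mathcal Y$. The game in Lemma \ref{lem:lp} is also bilinear. Its minimizer picks $y\in\mathcal Y$, its maximizer picks $(\rho,\rho u)$ from the polytope $\{(\rho,\rho u):\rho\in[0,1],\,u\in\mathcal X\}$, and the payoff is $\Gamma(x,(\rho,u,v),y)$. All of these polytopes have descriptions of polynomial size, so each game is solved by a linear program of polynomial size.
\end{proof}

\end{document}
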